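# ISOMORPHISMS OF GAUSSIAN AND POISSON SYSTEMS OVER LOCALLY COMPACT GROUPS

Claude

*Autonomous unpublished manuscript*

A Gaussian system is the measure-preserving action that an orthogonal representation induces on a Gaussian process. For every noncompact, locally compact Polish group, we prove that a Gaussian system is isomorphic to the Poisson system exactly when it is essentially free and its representation embeds in a multiple of the regular representation. In particular, white noise and the Poisson point process are isomorphic over every such nondiscrete group, amenable or not. The theorem covers discrete series representations, and it identifies the Bernoulli Gaussian actions of every countably infinite group.

We also prove that a free ergodic Gaussian system whose representation is not singular is the product of its singular part and a Poisson system.

**1. Introduction.** We determine which Gaussian actions of a locally compact group are isomorphic to its Poisson action. Stating the answer takes a few definitions.

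Throughout, $G$ is a noncompact, locally compact Polish group with identity $e$ and left Haar measure $\lambda$. A *system* is a measure-preserving Borel action of $G$ on a standard probability space. It is *free* if almost every point has trivial stabilizer. A *factor map* is a measure-preserving equivariant map, and an *isomorphism* is a factor map that is injective on a conull set.

If $G$ is nondiscrete, the *Poisson system* $\mathbb X$ is the Poisson point process on $G$ with intensity measure $\lambda$, under left translation. If $G$ is discrete, $\mathbb X$ denotes the Bernoulli shift $[0,1]^G$ with Lebesgue base measure.

Let $\pi$ be a strongly continuous orthogonal representation of $G$ on a separable real Hilbert space $H$. Let $\xi=(\xi(h))_{h\in H}$ be the centered Gaussian process with $\mathbb E\,\xi(h)\xi(h')=\langle h,h'\rangle$. The *Gaussian system* $\mathbb G_\pi$ is this process with the action
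$$(g\xi)(h)=\xi(\pi(g)^{-1}h).$$
The left regular representation gives *white noise* on $G$. We write $\Lambda$ for left translation on $\mathcal L:=L^2(G;\ell^2)$, the sum of infinitely many regular representations, and put $\mathbb W:=\mathbb G_\Lambda$. Following Hayes [6], we call $\pi$ *absolutely continuous* if it embeds in $\Lambda$.

THEOREM 1.1. *The following are equivalent.*

1. *$\mathbb G_\pi$ is isomorphic to $\mathbb X$.*
2. *$\mathbb G_\pi$ is free and is a factor of $\mathbb X$.*
3. *$\mathbb G_\pi$ is free and $\pi$ is absolutely continuous.*

Neither amenability nor unimodularity is assumed. Freeness can be verified in the main cases of interest.

COROLLARY 1.2. *We have $\mathbb G_\pi\cong\mathbb X$ in each of the following cases.*

(a) *$\pi$ is the regular representation.*

(b) *$G$ is countable, and $\pi$ is faithful and absolutely continuous.*

(c) *$G$ is a connected simple Lie group with trivial center, and $\pi$ is nonzero and absolutely continuous.*

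Mellick points out in [10, Question 1] that white noise and the Poisson process on $G$ have the same Koopman representation. This leaves the question of whether the actions themselves are isomorphic, which (a) settles. Part (c) includes the discrete series. For example, under the Möbius group, the Gaussian free field on the disk and the log-correlated field on the circle are both isomorphic to the Poisson process on $\mathrm{PSL}(2,\mathbb R)$; see Section 6.

Every representation decomposes as $\pi=\pi_a\oplus\pi_s$, where $\pi_a$ is absolutely continuous and $\pi_s$ is *singular*, meaning that it has no nonzero absolutely continuous subrepresentation. The next theorem comes from the same proof.

THEOREM 1.3. *If $\mathbb G_\pi$ is free and ergodic and $\pi_a\neq0$, then $\mathbb G_\pi\cong\mathbb G_{\pi_s}\times\mathbb X$.*

1.1. *Earlier work on the isomorphism problem.* Over $\mathbb Z$, it is classical that a Gaussian process with absolutely continuous spectral measure is Bernoulli. It is a factor of an i.i.d. process, and factors of Bernoulli shifts are Bernoulli. Ornstein and Weiss [11] extended this theory to a large class of amenable groups. The argument fails for general groups, since Popa [12] found free, non-Bernoulli factors of Bernoulli shifts over infinite Kazhdan groups. Coinduction from an amenable subgroup handles some representations. However, a countable group may have no infinite amenable subgroup, and a connected group has no proper open subgroup.

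For countable sofic groups, Hayes [6] computed the entropy of Gaussian systems from the decomposition $\pi_a\oplus\pi_s$; it is infinite when $\pi=\pi_a\neq0$. Seward [15] showed that singular representations give zero Rokhlin entropy. Boutonnet [3] gave mixing Gaussian systems that are not Bernoulli. We know of no earlier classification for general countable groups, or for any connected nonamenable group.

The closest work is that of Wilkens [18], which builds on Holroyd, Lyons and Soo [7] and on Soo and Wilkens [16]. For nondiscrete $G$, Theorem 1.1 and Proposition 1.5 of [18] show that Poisson systems of all intensities are isomorphic and that
$$\mathbb X\cong\mathbb X\times\mathbb X. \tag{1.1}$$

1.2. *Outline of the proof.* We use both (1.1) and the idea behind it. Wilkens finds markers in the process, harvests a continuous random variable near each marker, and uses it to fill a Voronoi cell with an independent process. The system thereby absorbs an independent factor. Our main task is the Gaussian analogue.

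PROPOSITION 1.4. *Let $\pi$ be nonzero and absolutely continuous, and let $Y$ be a system such that $Z:=Y\times\mathbb G_\pi$ is free and ergodic. Then $Z\cong Z\times\mathbb W$.*

In [18], a harvested point can be resampled without moving any marker, because disjoint regions are independent. A Gaussian field may be analytic, so that any open region determines all of it. If $\pi$ is irreducible, there is also no invariant subspace to reserve for markers. We therefore let the markers move slightly, and store the harvest in the digits of a quantity unaffected by such motion. This gives maps that are nearly injective, and Baire category gives an isomorphism.

Section 2 treats continuous fields and freeness. Section 3 converts noise into labels on markers. Section 4 builds the nearly injective maps, and Section 5 proves the results above. Section 6 gives applications.

**2. Gaussian systems over groups.** Fix a proper, left-invariant, compatible metric $d$ on $G$ [17], and let $B(g,r)$ denote the closed ball. A map is called equivariant if it commutes with each $g\in G$ almost surely. We use two standard facts [19, Appendix B]. A continuous action on a measure algebra has a Borel point realization. An equivariant map into a standard Borel $G$-space can be changed on a null set so that it commutes with every $g$ on an invariant conull set.

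Given an orthonormal basis $(b_i)$ of $H$, we identify $\xi$ with the i.i.d. sequence $(\xi(b_i))$. We set $\xi(h)=\sum_i\langle h,b_i\rangle\xi(b_i)$, with value $0$ if the series diverges. This is jointly Borel in $\xi$ and $h$. By Fubini's theorem, almost sure identities for fixed vectors remain valid for random vectors independent of $\xi$.

Direct sums of representations give products of systems. If $\Lambda\cong\pi\oplus\pi'$, then $\Lambda\cong\pi^{\oplus\infty}\oplus\pi'^{\oplus\infty}\cong\pi\oplus\Lambda$. Thus, for absolutely continuous $\pi$,
$$\mathbb G_\pi\times\mathbb W\cong\mathbb W. \tag{2.1}$$
In particular, $\mathbb W^m\cong\mathbb W$ for $m\ge1$. The matrix coefficients of such a $\pi$ vanish at infinity, so $\mathbb G_\pi$ is mixing and hence ergodic.

2.1. *Continuous fields.* Call $v\in H$ *mollified* if $v=\int f(g)\pi(g)v_0\,d\lambda(g)$ for some $f\in C_c(G)$ and $v_0\in H$. Such vectors are dense. We give $C(G)$ the topology of locally uniform convergence and the left translation action.

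LEMMA 2.1 (Field of a vector). *For mollified $v$, there is an equivariant Borel map $\xi\mapsto\phi_\xi\in C(G)$ such that $\phi_\xi(g)=\xi(\pi(g)v)$ almost surely for each $g$. For each bounded, compactly supported Borel function $a$, almost surely*
$$\int a\,\phi_\xi\,d\lambda=\xi\Big(\int a(g)\pi(g)v\,d\lambda(g)\Big). \tag{2.2}$$

PROOF. For any $h\in H$, the function $g\mapsto\xi(\pi(g)h)$ is almost surely locally integrable. Moreover,
$$\int a(g)\,\xi(\pi(g)h)\,d\lambda(g)=\xi\Big(\int a(g)\pi(g)h\,d\lambda(g)\Big),$$
since the difference has second moment zero by Fubini's theorem. Define
$$\phi_\xi(g):=\int f(g^{-1}k)\,\xi(\pi(k)v_0)\,d\lambda(k).$$
This is continuous in $g$ by dominated convergence. The identity with $h=v_0$ gives $\phi_\xi(g)=\xi(\pi(g)v)$ almost surely, and hence equivariance. The identity with $h=v$ gives (2.2). □

2.2. *The freeness hypothesis.* Faithfulness of $\pi$ does not always imply freeness. The representation of $\mathrm{SO}(3)^{\mathbb Z}\rtimes\mathbb Z$ on $\ell^2(\mathbb Z;\mathbb R^3)$ is faithful. It is absolutely continuous, being induced from a compact open subgroup. Yet every point of $(\mathbb R^3)^{\mathbb Z}$ has a nontrivial stabilizer.

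LEMMA 2.2 (Freeness). *The system $\mathbb G_\pi$ is free in each case of Corollary 1.2. Consequently, $\mathbb W$ is free.*

PROOF. Fix $k_0\ne e$. By second countability, it suffices to find a neighborhood $N$ of $k_0$ such that, almost surely, no element of $N$ fixes $\xi$. Note that $k\xi=\xi$ implies $\phi_\xi(k)=\phi_\xi(e)$ for the field of a mollified vector.

(a) Choose a mollified unit vector $v\in L^2(G)$ whose compact support $A$ is so small that $NA\cap A=\varnothing$ for some compact neighborhood $N$ of $k_0$. Then $\phi_\xi(e)$ is independent of $\phi_\xi|_N$. The event $\phi_\xi(e)>\max_N\phi_\xi$ therefore has positive probability, and on it no element of $N$ fixes $\xi$.

Since $G$ is noncompact, we can choose $g_1,g_2,\dots$ so that the sets $(N\cup\{e\})Ag_n$ are disjoint. Normalized right translations are orthogonal and commute with $\pi$. The translates of $v$ supported on the sets $Ag_n$ thus give independent copies of the event. Almost surely one of them occurs. Since white noise is a factor of $\mathbb W$, the latter is also free.

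(b) Take $N=\{k_0\}$ and choose $v$ with $\pi(k_0)v\ne v$. Then $\xi(\pi(k_0)v)\ne\xi(v)$ almost surely.

(c) The elements $k$ for which $\pi(k)-1$ has finite rank form a normal subgroup. Because matrix coefficients vanish at infinity, $H$ is infinite-dimensional, and $\pi(k)-1$ is injective whenever $k^n\to\infty$. Such $k$ exist, so the subgroup is proper. It is trivial because $G$ is simple as an abstract group.

Let $n=\dim G+1$. Choose $v_1,\dots,v_n$, mollified by smooth functions, such that the vectors $(\pi(k_0)-1)v_i$ are linearly independent. Their fields $\phi^1,\dots,\phi^n$ are smooth. The Gaussian vectors $\Phi(k):=(\phi^i(k)-\phi^i(e))_{i\le n}$ have uniformly bounded densities for $k$ in a small closed coordinate ball $N$ around $k_0$.

Take an $\varepsilon$-net in $N$ with $O(\varepsilon^{1-n})$ points. If $\Phi$ is $L$-Lipschitz on $N$ and has a zero there, then $|\Phi|\le L\varepsilon$ at a net point. For fixed $L$ this has probability $O(\varepsilon)$. Letting $\varepsilon\to0$ and then $L\to\infty$ shows that $\Phi$ almost surely has no zero in $N$. □

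**3. Markers, cells and labels.** A *marker set* over a system $Z$ is an equivariant Borel assignment of a nonempty, locally finite set $S(z)\subset G$ to almost every $z\in Z$. It is *separated* if distances between distinct markers are bounded below by a positive constant.

LEMMA 3.1 (Colored markers). *A free ergodic system $Z$ has a separated marker set. For any separated marker set $S$ and any $r>0$, there is a finite partition $S=S_1\sqcup\dots\sqcup S_m$ into marker sets such that distinct points of each $S_j$ are more than $2r$ apart.*

PROOF. By the cross-section theorem ([5]; see [9, Theorem 4.2]), there are a Borel set $D\subset Z$ and a neighborhood $V$ of $e$ such that $GD$ is conull and the action map $V\times D\to Z$ is injective. Then $\{g:g^{-1}z\in D\}$ is a separated marker set.

Now let $S$ be separated, and restrict to an invariant conull set on which the action is free. On $\{z:e\in S(z)\}$, join $z$ to $s^{-1}z$ whenever $s\in S(z)$ and $0<d(e,s)\le2r$. This Borel graph has bounded degree and no loops. Such a graph has a proper Borel coloring with finitely many colors [8, Proposition 4.6]. Give $s\in S(z)$ the color of $s^{-1}z$. By ergodicity, each color is almost surely present or almost surely absent. Discard the absent ones. □

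Let $\mathbb T=\mathbb R/\mathbb Z$, and write $|\cdot|_{\mathbb T}$ for the distance to $0$. The *labeled system* $Z[S]$ consists of pairs $(z,U)$ where, given $z$, the labels $U=(U_s)_{s\in S(z)}$ are independent and uniform in $\mathbb T$. The group moves each label with its marker. An isomorphism between extensions of $Z$ is *over $Z$* if it preserves $z$.

REMARK 3.2 (Relabeling). Suppose an extension of $Z$ is generated by $z$ and by variables $x_s$, $s\in S(z)$, which lie in a standard Borel space and move with their markers. Suppose that, given $z$, these variables are independent, with atomless laws that are Borel in $(z,s)$ and unchanged under $(z,s)\mapsto(gz,gs)$. Then the extension is isomorphic to $Z[S]$ over $Z$.

Indeed, fix a Borel injection $T$ into $[0,1]$, and let $F_{z,s}$ be the conditional distribution function of $T(x_s)$. Given $z$, the variable $F_{z,s}(T(x_s))$ is uniform and almost surely determines $x_s$.

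Assign each $g\in G$ to its nearest marker $s$. Break ties by minimizing the value at $g^{-1}s$ of a fixed Borel injection $G\to[0,1]$; compare [1]. This gives an equivariant Borel partition of $G$ into *cells* $C_s$. Each $C_s$ is a neighborhood of $s$. We will not need the cells to be bounded.

LEMMA 3.3 (Gaussian coordinates in cells). *Let $S$ be a marker set over $Z$, and let $w_s\in\mathcal L$ depend on $(z,s)$ in a Borel, equivariant way. There are Borel, equivariant orthonormal bases $(u_{s,i})_{i\ge0}$ of $L^2(C_s;\ell^2)$ such that*
$$\big\|\,w_s-\|w_s\|u_{s,0}\,\big\|\le2\,\|1_{G\setminus C_s}w_s\|. \tag{3.1}$$
*For $(z,W)\in Z\times\mathbb W$, put $x_s:=(W(u_{s,i}))_{i\ge0}$. Given $z$, the $x_s$ are independent standard Gaussian sequences and together determine $W$. In particular, $Z\times\mathbb W\cong Z[S]$ over $Z$.*

PROOF. Fix an orthonormal basis $(b_i)$ of $\mathcal L$. Apply the Gram–Schmidt procedure to
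$$1_{C_s}w_s,\quad 1_{C_s}\Lambda(s)b_1,\quad 1_{C_s}\Lambda(s)b_2,\ \dots,$$
skipping any vector in the span of its predecessors. The procedure is Borel and equivariant, and it gives an infinite basis because $\lambda(C_s)>0$. Both $w_s$ and $\|w_s\|u_{s,0}$ lie within $\|1_{G\setminus C_s}w_s\|$ of $1_{C_s}w_s$, which gives (3.1).

Together the $u_{s,i}$ form an orthonormal basis of $\mathcal L$. This proves the claim about the $x_s$. For the last assertion, take $w_s=0$ and apply Remark 3.2. □

LEMMA 3.4 (Poisson processes in cells). *Let $G$ be nondiscrete, and let $\nu$ be a nonzero $\sigma$-finite measure on a standard Borel space $E$. Let $\mathbb X_\nu$ be the Poisson process $\Pi$ on $G\times E$ with intensity $\lambda\times\nu$, where $G$ acts on the first coordinate. If $Z$ has a marker set, then $Z\times\mathbb X_\nu\cong Z\times\mathbb W$.*

PROOF. Let $S$ be the marker set and put $\Pi_s:=s^{-1}(\Pi|_{C_s\times E})$. Given $z$, these processes are independent. Since $\lambda$ is atomless, the only possible atom in the law of $\Pi_s$ is the empty configuration.

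Let $S':=\{s\in S:\Pi_s\neq\varnothing\}$, and let $Z'$ be the factor generated by $(z,S')$. Then $S'$ is a marker set over $Z'$. Given $(z,S')$, the $\Pi_s$ with $s\in S'$ are independent and have atomless laws. Remark 3.2 and Lemma 3.3 give
$$Z\times\mathbb X_\nu\cong Z'[S']\cong Z'\times\mathbb W.$$
As $\mathbb W\cong\mathbb W^2$, it follows that $Z\times\mathbb X_\nu\cong Z\times\mathbb X_\nu\times\mathbb W$. The last system is generated over $Z$ by the pairs $(\Pi_s,x_s)$, $s\in S$, which are conditionally independent with atomless laws. It is therefore isomorphic to $Z[S]\cong Z\times\mathbb W$. □

PROPOSITION 3.5. *We have $\mathbb W\cong\mathbb X$.*

PROOF. If $G$ is discrete, both are Bernoulli shifts with atomless base. Suppose $G$ is nondiscrete. The Poisson points form a marker set over $\mathbb X$, and $\mathbb W$ has a marker set by Lemmas 2.2 and 3.1. Using (1.1), Lemma 3.4 twice, and (2.1), we obtain
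$$\mathbb X\cong\mathbb X\times\mathbb X\cong\mathbb X\times\mathbb W\cong\mathbb W\times\mathbb W\cong\mathbb W. \qquad\square$$

**4. Harvesting at peaks.** Let $Z=Y\times\mathbb G_\pi$ be as in Proposition 1.4. We write $z=(y,\xi)$ and regard $H$ as an invariant subspace of $\mathcal L$. Fix a mollified unit vector $v\in H$ with field $\phi_\xi$. For $W\in\mathbb W$, let $\phi_W$ be the corresponding field of $W|_H$.

Put $\rho(g):=\langle\pi(g)v,v\rangle$, and choose $R$ with $\{\rho>1/2\}\subset B(e,R)$. Given a level $\kappa>0$, we call $s\in G$ a *peak* of $f\in C(G)$ if:

1. $f(s)>\kappa$;
2. $f(sg)<\kappa$ for every $g\in B(e,R+2)$ with $\rho(g)\le1/2$.

The second condition ranges over a compact set, so being a peak is an open condition on $(s,f)$. Define the *mass* of $f$ at $s$ by
$$M_s(f):=\int_{B(s,R+1)}(f-\kappa)_+^2\,d\lambda.$$
If $s$ is a peak, the function $(f-\kappa)_+$ vanishes on $B(s,R+2)\setminus B(s,R)$. Hence
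$$M_{s'}(f)=M_s(f)\quad\text{whenever $s$ is a peak of $f$ and } d(s,s')\le1. \tag{4.1}$$
Thus an approximate location of a peak determines its mass exactly.

LEMMA 4.1 (Markers at peaks). *For some $\kappa>0$, there is a separated marker set $S$ over $Z$ consisting of peaks of $\phi_\xi$.*

PROOF. The field $\phi^\perp:=\phi_\xi-\phi_\xi(e)\rho$ is independent of $\phi_\xi(e)$. Choose $\kappa$ so that $|\phi^\perp|\le\kappa/4$ on $B(e,R+2)$ with positive probability. If this holds and $\kappa<\phi_\xi(e)<3\kappa/2$, then $e$ is a peak. So the open set of peaks is nonempty with positive probability.

Let $S_0$ be a separated marker set. Each right translate $S_0h$ is also a separated marker set. As $h$ ranges over a countable dense subset of $G$, the union of these translates is dense. For some fixed $h$, the set $S(z)$ of peaks in $S_0(z)h$ is therefore nonempty with positive probability. By ergodicity it is almost surely nonempty. □

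Fix such $\kappa$ and $S$. For $s\in S(z)$, define
$$w_s:=2\int_{B(s,R+1)}(\phi_\xi(g)-\kappa)_+\,\pi(g)v\,d\lambda(g),\qquad \sigma_s:=\|w_s\|.$$
The vector $w_s$ is the gradient of the mass, and it is equivariant. The weight $(\phi_\xi(g)-\kappa)_+$ is positive near $s$. Within the ball, it vanishes wherever $\rho(s^{-1}g)\le1/2$. Thus $\langle w_s,\pi(s)v\rangle>0$, and so $\sigma_s>0$.

LEMMA 4.2 (Labels from digits). *Give $\mathbb R^{\mathbb N}$ the standard Gaussian product measure. There are measure space isomorphisms $L_\tau:\mathbb R^{\mathbb N}\to\mathbb T$, $\tau>0$, jointly Borel in $(\tau,x)$, such that*
$$|L_\tau(x)-\tau x_0|_{\mathbb T}\le\varepsilon(\tau)\quad\text{for all }x,$$
*where $\varepsilon$ is Borel and $\varepsilon(\tau)\to0$ as $\tau\to\infty$.*

PROOF. Fix a Borel injection $Q:\mathbb R^{\mathbb N}\to(0,1)$. With $n=\lceil\tau\rceil$ and $\{\cdot\}$ denoting the fractional part, set
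$$T_\tau(x):=\frac{\lfloor n\{\tau x_0\}\rfloor+Q(x)}{n}.$$
This map is injective and differs from $\{\tau x_0\}$ by at most $1/n$. Its distribution function $F_\tau$ is continuous, so $L_\tau:=F_\tau\circ T_\tau$ is a measure space isomorphism.

By the Riemann–Lebesgue lemma, $\{\tau x_0\}$ converges in law to the uniform distribution. The same holds for $T_\tau$, so $F_\tau(t)\to t$ uniformly on $[0,1]$. Take $\varepsilon(\tau):=1/n+\sup_{0\le t\le 1}|F_\tau(t)-t|$. □

Choose a Polish topology on $Y$ generating its Borel sets, and give $\mathbb G_\pi$ the product topology of its coordinates. Let $d_Z$ be a bounded complete metric for the resulting topology on $Z$. Lusin's theorem has the following consequence.

REMARK 4.3 (Continuity in probability). Suppose random elements $z_n$ of $Z$ converge in probability to $z$, and all have the same law as $z$. Then $\beta(z_n)\to\beta(z)$ in probability for every Borel map $\beta$ into a separable metric space.

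Put $\Omega:=Z[S]$, and let $p:\Omega\to Z$ be the projection. We call a factor map $q:\Omega\to Z$ *split* if it is the first coordinate of an isomorphism $\Omega\to Z\times\mathbb W$. By Lemma 3.3, $p$ is split. Fix Borel maps $s_1,s_2,\dots:Z\to G$ that list the points of $S(z)$. The listing need not be equivariant.

PROPOSITION 4.4 (Nearly injective split maps). *There are split maps $q_n$ and Borel maps $\beta_{n,i}:Z\to\mathbb T$ such that, in probability on $\Omega$,*
$$q_n(z,U)\to z\qquad\text{and}\qquad\beta_{n,i}(q_n(z,U))\to U_{s_i(z)}\quad\text{for every }i.$$

PROOF. The construction has three parameters: $k>0$, $r>0$ and $0<\eta<1/2$. Let $S=S_1\sqcup\dots\sqcup S_m$ be the coloring given by Lemma 3.1 for $r$. We work on $Z\times\mathbb W^m$, with points $(z,W_1,\dots,W_m)$.

*The perturbation.* Put $c:=(1-\sum_{j=1}^m\eta^{2j})^{1/2}$ and
$$\xi':=c\,\xi+\sum_{j=1}^m\eta^jW_j|_H,\qquad z':=(y,\xi').$$
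Choose an orthogonal matrix with first row $(c,\eta,\dots,\eta^m)$. Apply it to $(\xi,W_1|_H,\dots,W_m|_H)$, leaving $y$ and the $W_j|_{H^\perp}$ unchanged. This is an automorphism of $Z\times\mathbb W^m$ with first coordinate $z'$. For $0\le j\le m$, let
$$f_j:=c\,\phi_\xi+\sum_{l=1}^{j}\eta^l\phi_{W_l}.$$
Then $f_m=\phi_{\xi'}$ almost surely.

*The labels.* For each $j$, apply Lemma 3.3 to the marker set $S_j$, the vectors $w_s$ and the noise $W_j$. For $s\in S_j(z)$, this gives a sequence $x_s$ with first entry $W_j(u_{s,0})$. The cell of $s$ for the marker set $S_j$ contains $B(s,r)$. Define
$$U_s:=L_{k\sigma_s}(x_s)+k\eta^{-j}M_s(f_{j-1})\pmod 1,\qquad s\in S_j(z). \tag{4.2}$$
The second term compensates modulo $1$ for a known offset, as in Tomlinson's precoding [20]. It depends only on $z,W_1,\dots,W_{j-1}$.

Given these variables, the labels $(U_s)_{s\in S_j(z)}$ are therefore independent and uniform, and they determine $W_j$. Induction on $j$ shows that
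$$\Psi(z,W_1,\dots,W_m):=(z,U)$$
is a measure space isomorphism onto $\Omega$. Every ingredient of (4.2) is equivariant, so $\Psi$ is an isomorphism of systems. Since $\mathbb W^m\cong\mathbb W$, the map $q:=z'\circ\Psi^{-1}$ is split.

*Recovering the labels.* Let $j_i(z)$ be the color of $s_i(z)$, and define
$$\beta_i(z):=k\,\eta^{-j_i(z)}M_{s_i(z)}(\phi_\xi)\pmod 1.$$
Fix $i$, and abbreviate $s=s_i(z)$ and $j=j_i(z)$. Hold $k$ and $r$ fixed and let $\eta\to0$. Then $z'\to z$, and each $f_l$ converges locally uniformly to $\phi_\xi$.

By Remark 4.3, with probability tending to one we have $j_i(z')=j$ and $d(s_i(z'),s)\le1$. Since the peak condition is open, $s$ is also a peak of $f_m$ with probability tending to one. On these events, (4.1) gives
$$\beta_i(z')=k\eta^{-j}M_s(f_m)\pmod 1. \tag{4.3}$$

Next, $\eta^{-j}(f_m-f_{j-1})\to\phi_{W_j}$ locally uniformly. The inequality $|(a+b)_+^2-a_+^2-2a_+b|\le b^2$ therefore yields
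$$\eta^{-j}\big(M_s(f_m)-M_s(f_{j-1})\big)\longrightarrow2\int_{B(s,R+1)}(\phi_\xi-\kappa)_+\,\phi_{W_j}\,d\lambda=W_j(w_s). \tag{4.4}$$
The last equality is (2.2), applied conditionally on $z$. Combining (4.2), (4.3) and (4.4), we find
$$\beta_i(z')-U_s\longrightarrow kW_j(w_s)-L_{k\sigma_s}(x_s)$$
in probability in $\mathbb T$. By Lemma 4.2, the distance of this limit from $0$ is at most
$$k\,|W_j(w_s-\sigma_su_{s,0})|+\varepsilon(k\sigma_s).$$
Given $z$, the variable $W_j(w_s-\sigma_su_{s,0})$ is a centered Gaussian. By (3.1), its standard deviation is at most $2\|1_{G\setminus B(s,r)}w_s\|$. Consequently,
$$\limsup_{\eta\to0}\,\mathbb E\,|\beta_i(z')-U_s|_{\mathbb T}\le\mathbb E\min\big\{1,\ 2k\|1_{G\setminus B(s,r)}w_s\|\big\}+\mathbb E\min\{1,\varepsilon(k\sigma_s)\}.$$

Neither $s$ nor $w_s$ depends on the parameters, and $\sigma_s>0$. By dominated convergence, the second term tends to zero as $k\to\infty$. For fixed $k$, the first term tends to zero as $r\to\infty$.

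Given $n$, we can thus choose first $k$, then $r$, then $\eta$, so that
$$\mathbb E\,d_Z(z',z)<1/n\qquad\text{and}\qquad\mathbb E\,|\beta_i(z')-U_{s_i(z)}|_{\mathbb T}<1/n\quad\text{for }i\le n.$$
Let $q_n$ and $\beta_{n,i}$ be the resulting maps. □

**5. The isomorphism.** We now pass from nearly injective maps to an injective one. The use of Baire category for isomorphism theorems goes back to Burton and Rothstein [4]. The form used here is a measurable analogue of Bing's shrinking criterion [2] and of one-sided approximate intertwining in operator algebras [13].

PROOF OF PROPOSITION 1.4. Give the factor maps $\Omega\to Z$, modulo null sets, the metric $\mathbb E\,d_Z(q,q')$. This space is complete. A limit in probability of factor maps has the correct law, and it is equivariant by Remark 4.3, applied to the action of each $g$. Let $\mathcal F$ be the closure of the set of split maps.

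For $F\in L^2(\Omega)$ and $q\in\mathcal F$, put
$$\Delta_F(q):=\inf_{\beta\in L^2(Z)}\|F-\beta\circ q\|_2.$$
For each $\beta$, the map $q\mapsto\beta\circ q$ is continuous in probability by Remark 4.3. It is continuous in $L^2$ because the law of $\beta\circ q$ does not depend on $q$. Hence $\{q:\Delta_F(q)<\delta\}$ is open for every $\delta>0$.

We claim that the maps of Proposition 4.4 satisfy
$$\Delta_F(q_n)\to0\quad\text{for all }F\in L^2(\Omega). \tag{5.1}$$
The map $J(z,U):=(z,(U_{s_i(z)})_i)$ is a Borel injection of $\Omega$ into $Z\times\mathbb T^{\mathbb N}$. It is the limit in probability of $(q_n,(\beta_{n,i}\circ q_n)_i)$, which is a function of $q_n$. So (5.1) holds when $F$ is a bounded continuous function of $J$. Such functions are dense in $L^2(\Omega)$, and $\Delta_F(q)$ is $1$-Lipschitz in $F$. This proves the claim.

Every split map has the form $p\circ\theta$ for an automorphism $\theta$ of $\Omega$. The maps $q_n\circ\theta$ are split and converge to $p\circ\theta$. By (5.1),
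$$\Delta_F(q_n\circ\theta)=\Delta_{F\circ\theta^{-1}}(q_n)\to0.$$
Thus each open set $\{\Delta_F<\delta\}$ is dense in $\mathcal F$.

Baire's theorem gives a $q\in\mathcal F$ with $\Delta_F(q)=0$ for all $F$ in a countable dense subset of $L^2(\Omega)$. Every measurable function on $\Omega$ is then almost surely a function of $q$, so $q$ is an isomorphism. By Lemma 3.3,
$$Z\cong\Omega\cong Z\times\mathbb W. \qquad\square$$

PROOF OF THEOREM 1.3. Proposition 1.4, (2.1) and Proposition 3.5 give
$$\mathbb G_\pi\cong\mathbb G_{\pi_s}\times\mathbb G_{\pi_a}\times\mathbb W\cong\mathbb G_{\pi_s}\times\mathbb W\cong\mathbb G_{\pi_s}\times\mathbb X. \qquad\square$$

PROOF OF THEOREM 1.1. Under (3), $\pi=\pi_a$ is nonzero and $\mathbb G_\pi$ is ergodic, so Theorem 1.3 gives (1). Since $\mathbb X\cong\mathbb W$ is free, (1) implies (2).

Assume (2). Then $\pi$ embeds in the Koopman representation on the mean-zero functions in $L^2(\mathbb W)$. By the Wiener chaos decomposition, this is the sum over $n\ge1$ of the $n$th symmetric tensor powers of $\Lambda$. By Fell's absorption principle, $\Lambda^{\otimes n}\cong\Lambda$. Hence the sum embeds in $\Lambda$, and (3) holds. □

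Corollary 1.2 follows from Theorem 1.1 and Lemma 2.2.

**6. Free fields and Lévy noises.** We end with two applications and a question. Let $\mathrm{PSL}(2,\mathbb R)$ act on the unit disk $\mathbb D$ by Möbius transformations, which preserve the Dirichlet inner product. The *Gaussian free field* with zero boundary values is the Gaussian system of $H^1_0(\mathbb D)$ with this inner product. The *log-correlated field* on the circle, modulo constants, is the Gaussian system of the finite-energy harmonic functions on $\mathbb D$ modulo constants. The latter representation is irreducible.

COROLLARY 6.1 (Free fields). *Both fields are isomorphic to the Poisson system over $\mathrm{PSL}(2,\mathbb R)$.*

PROOF. The map $h\mapsto dh$ embeds either Hilbert space isometrically and equivariantly in the square-integrable $1$-forms on the hyperbolic plane. A $1$-form defines a function on the unit tangent bundle, which is $G$, and the two $L^2$ norms are proportional. Both representations are therefore absolutely continuous, and Corollary 1.2(c) applies. □

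For nondiscrete $G$, a *Lévy noise* is an independently scattered, infinitely divisible random measure on $G$ whose law on a bounded Borel set depends only on the Haar measure of that set. Gamma and stable noises are examples.

COROLLARY 6.2 (Lévy noises). *Over a nondiscrete $G$, every nondeterministic Lévy noise is isomorphic to $\mathbb X$.*

PROOF. By the Lévy–Itô decomposition [14], the noise determines, and is determined by, its Gaussian part and its process of jumps. These are independent. The first is trivial or a white noise. The second is trivial or $\mathbb X_\nu$, where $\nu$ is the Lévy measure. By Corollary 1.2(a) and (1.1), it suffices to show that $\mathbb X_\nu\cong\mathbb X$.

If $\nu$ is concentrated at one point, this is [18, Theorem 1.1]. Otherwise, write $\nu=\nu_1+\nu_2$ with $\nu_1,\nu_2$ nonzero and mutually singular, and with $\nu_1$ finite. The points of $\mathbb X_{\nu_1}$ project to a marker set. Applying Lemma 3.4 twice gives
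$$\mathbb X_\nu\cong\mathbb X_{\nu_1}\times\mathbb X_{\nu_2}\cong\mathbb X_{\nu_1}\times\mathbb W\cong\mathbb W\times\mathbb W\cong\mathbb X. \qquad\square$$

The isomorphisms in [18] are finitary. Ours come from a category argument, which gives no control of coding windows.

QUESTION 1. Are white noise and the Poisson process finitarily isomorphic over every nondiscrete $G$?

## REFERENCES

[1] ABÉRT, M. and MELLICK, S. (2022). Point processes, cost, and the growth of rank in locally compact groups. *Israel J. Math.* **251**.

[2] BING, R. H. (1952). A homeomorphism between the 3-sphere and the sum of two solid horned spheres. *Ann. of Math.* **56**.

[3] BOUTONNET, R. (2012). On solid ergodicity for Gaussian actions. *J. Funct. Anal.* **263**.

[4] BURTON, R. and ROTHSTEIN, A. (1977). Isomorphism theorems in ergodic theory. Technical report, Oregon State Univ.

[5] FORREST, P. (1974). On the virtual groups defined by ergodic actions of $\mathbb R^n$ and $\mathbb Z^n$. *Adv. Math.* **14**.

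[6] HAYES, B. (2017). Sofic entropy of Gaussian actions. *Ergodic Theory Dynam. Systems* **37**.

[7] HOLROYD, A. E., LYONS, R. and SOO, T. (2011). Poisson splitting by factors. *Ann. Probab.* **39**.

[8] KECHRIS, A. S., SOLECKI, S. and TODORCEVIC, S. (1999). Borel chromatic numbers. *Adv. Math.* **141**.

[9] KYED, D., PETERSEN, H. D. and VAES, S. (2015). $L^2$-Betti numbers of locally compact groups and their cross section equivalence relations. *Trans. Amer. Math. Soc.* **367**.

[10] MELLICK, S. The Palm groupoid of a point process and factor graphs on amenable and Property (T) groups. arXiv:2101.07238.

[11] ORNSTEIN, D. S. and WEISS, B. (1987). Entropy and isomorphism theorems for actions of amenable groups. *J. Anal. Math.* **48**.

[12] POPA, S. (2006). Some computations of 1-cohomology groups and construction of non-orbit-equivalent actions. *J. Inst. Math. Jussieu* **5**.

[13] RØRDAM, M. (2002). *Classification of Nuclear, Simple C\*-Algebras*. Encyclopaedia Math. Sci. **126**. Springer.

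[14] SATO, K. (1999). *Lévy Processes and Infinitely Divisible Distributions*. Cambridge Univ. Press.

[15] SEWARD, B. The Koopman representation and positive Rokhlin entropy. arXiv:1804.05270.

[16] SOO, T. and WILKENS, A. (2019). Finitary isomorphisms of Poisson point processes. *Ann. Probab.* **47**.

[17] STRUBLE, R. A. (1974). Metrics in locally compact groups. *Compos. Math.* **28**.

[18] WILKENS, A. (2023). Isomorphisms of Poisson systems over locally compact groups. *Ann. Probab.* **51**.

[19] ZIMMER, R. J. (1984). *Ergodic Theory and Semisimple Groups*. Birkhäuser.

[20] TOMLINSON, M. (1971). New automatic equaliser employing modulo arithmetic. *Electron. Lett.* **7**.
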